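# Elliptic arrangements and mixed Tate motives over abelian extensions of imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper, we prove an analogue of Kronecker's Jugendtraum for periods. Let $K$ be an imaginary quadratic field and $E$ an elliptic curve with complex multiplication by its integers. The torsion points of $E$ generate the abelian extensions of $K$. We show that they also generate all mixed Tate motives over the rings of integers of these extensions.

Terasoma [T] expressed sums of $\chi(n)/l_1(n)\cdots l_m(n)$ over rational convex cones by cyclotomic multiple zeta values. Over $K$ there are no cones. Their place is taken by a second family of linear forms, which enters through its complex conjugate:
$$\sum_n\frac{\chi(n)}{l_1(n)\cdots l_m(n)\,\overline{l'_1(n)\cdots l'_m(n)}} .$$
Terasoma's values are periods of pairs of arrangements in a torus. Ours come from pairs of arrangements in $E^m$. The cohomology of such a pair is not of mixed Tate type, but it has a mixed Tate direct summand. Our main theorem says that these summands generate every mixed Tate motive over $\mathcal O_F$, for every finite abelian extension $F/K$. In particular, every period of such a motive is a polynomial in $(2\pi i)^{\pm1}$ and iterated integrals of elliptic units.

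Generation theorems of this kind were proved for $\mathbf G_m-\mu_N$, for a few small $N$, by Deligne [De] and Brown [Br1]. Kupers, Rudenko and Sierra [KRS] proved that mixed Tate motives over any number field are generated by multiple polylogarithms, with no control of the arguments. For abelian extensions of $K$, Deninger [Den] obtained the simple extensions of Tate motives from torsion points. Goncharov [G] and Malkin [M] related the next step, at a fixed level, to Bianchi threefolds. We allow all levels and treat all iterated extensions.

The paper is organized as follows. After stating the theorem, we construct the motives and an integral expression for the sums. We show that the class of each motive depends only on a symbol in the Koszul dual of an algebra of Steinberg modules. This reduces the problem to the homology of $GL_m(K)$ with coefficients in adelic Schwartz functions. The obstructions to building iterated extensions lie in degree $2m-3$, where this homology vanishes. An explicit cycle of degree $2m-2$ produces $K_{2m-1}$.

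## 2. Elliptic iterated integrals and zeta values of pairs of frames

Let $K\subset\mathbf C$ have integers $\mathcal O$ and finite adeles $\mathbf A$, and put $k=K^{ab}$. Fix a prime $\mathfrak p$ and write $\mathbf A=K_{\mathfrak p}\times\mathbf A'$. Choose $E/k$ with $E(\mathbf C)=\mathbf C/\mathcal O$, twisted so that all its torsion points are $k$-rational.

**Definition 2.1.** An *elliptic iterated integral* is a number $\int_\gamma d\log u_1\cdots d\log u_m$. Here the $u_i\in k(E)^\times$ have divisors supported on torsion points, and $\gamma$ is a path between torsion points which avoids these divisors.

Let $W$ be a $K$-vector space of dimension $m\ge1$, $V$ its dual, and $V_{\mathbf C}=V\otimes_K\mathbf C$. Let $\mathcal F(W)$ be the space of locally constant, compactly supported complex functions on $V\otimes\mathbf A$. For $n\in W$ put $\mathbf e_n(z)=\exp 2\pi i(n(z)+\overline{n(z)})$. We normalize the Fourier transform $\hat f$, and a constant volume form on $V_{\mathbf C}$ giving rational covolume to lattices of $V$, so that Poisson's formula reads
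$$\delta_f:=\sum_{g\in V}f(g)\delta_g=\sum_{n\in W}\hat f(n)\,\mathbf e_n\,\mathrm{vol}.$$
The Fourier transform at $\mathfrak p$ alone turns $f$ into a function on
$$Y(W)=(W\otimes K_{\mathfrak p})\times \mathrm{Hom}_K(W,\mathbf A').$$
For an open set $U\subset Y(W)$, let $\mathcal F(U)$ consist of those $f$ for which this function is supported in $U$. Put $Y^\circ=\{(n,x)\mid n\ne0,\ x\ne0\}$.

**Definition 2.2.**

1. A *frame* $a=(a_1,\dots,a_m)$ is an ordered decomposition of $W$ into lines. We put $a_I=\sum_{i\in I}a_i$, choose coordinates $a_i^*\in V$ for $a$, and put $\omega_a=d\log a_1^*\wedge\dots\wedge d\log a_m^*$.
2. A pair of frames $(a,b)$ is *generic* at $(n,x)\in Y(W)$ if the following hold for all $I,J$.

   (G1) If $a_I\cap b_J\neq0$, then $x$ is not identically zero on $a_I\cap b_J$.

   (G2) If $a_I+b_J\ne W$, then $n\notin(a_I+b_J)\otimes K_{\mathfrak p}$.

   These points form an open set $Y_{a,b}$. We put $Y_a=Y_{a,a}$.
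3. For $f\in\mathcal F(Y_{a,b})$, the *zeta value* of the pair is
$$Z(a,b,f)=\lim_{t\to+0}\sum_{n\in W}\frac{\hat f(n)\,e^{-t\|n\|^2}}{a_1^*(n)\cdots a_m^*(n)\,\overline{b_1^*(n)\cdots b_m^*(n)}} .$$
4. The *Coxeter pair* of a basis $p_1,\dots,p_m$ is given by $a_i=Kp_i$ and $b_i=K(p_i-p_{i-1})$, where $p_0=0$.

The limit exists by Proposition 3.3. For a Coxeter pair the denominator is $\prod_i n_i\overline{(n_i+\dots+n_m)}$, as for a multiple zeta value. The space $\mathcal F(Y_{a,b})$ is defined by conditions on supports and by the vanishing of certain integrals, so it is spanned by $\mathbf Q$-valued functions.

We can now state the main theorem.

**Theorem 2.3.** *Let $F/K$ be a finite abelian extension and $X$ a mixed Tate motive over $\mathcal O_F$.*

1. *Over $k$, the motive $X$ is a subquotient of a sum of Tate twists of mixed Tate summands of motives $H^m(A-D_a,D_b-D_a)$. Here $A$ is isogenous to $E^m$, and $D_a,D_b$ are unions of torsion cosets of codimension one.*
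2. *Every period of $X$ is a polynomial over $k$ in $(2\pi i)^{\pm1}$ and elliptic iterated integrals.*
3. *Every single-valued period of $X$ is a $k$-linear combination of $1$ and numbers $(2\pi i)^{-m}Z(a,b,f)$ with $\mathbf Q$-valued $f$. Conversely, each of these numbers is a single-valued period of a mixed Tate motive over $k$, and is a polynomial over $K$ in those attached to Coxeter pairs.*

**Remark 2.4.**

1. There is no hypothesis on the class number of $K$. We give no bound for the orders of the torsion points.
2. Steinberg modules were connected with polylogarithms on tori by Charlton, Radchenko and Rudenko [CRR]. The plan of combining a vanishing theorem for the homology of $GL_m$ with a regulator computation follows [KRS], where the coefficients are trivial.
3. Our cycles are evaluated against a relative of the Eisenstein cocycles of [BCG] and [SV].

## 3. First reduction, motives of pairs and their integral expression

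We recall some facts from [DG] and [Br2]. Let $\mathcal H=\bigoplus\mathcal H_m$ be the Hopf algebra of mixed Tate motives over $k$, tensored with $\mathbf C$. The space $\mathcal H_m$ is spanned by matrix coefficients $[M;v,\lambda]$, where $v\in \mathrm{gr}^W_{2r+2m}M$ and $\lambda\in(\mathrm{gr}^W_{2r}M)^*$. They are compatible with morphisms, and
$$\Delta[M;v,\lambda]=\sum_i[M;v_i,\lambda]\otimes[M;v,v_i^*]$$
for a graded basis $(v_i)$. The primitive part of $\mathcal H_m$ is $K_{2m-1}(k)\otimes\mathbf C$.

The single-valued period is a ring homomorphism $\mathrm{sv}:\mathcal H\to\mathbf C$. On the primitive part of $\mathcal H_m$ it is a non-zero multiple of the Beilinson regulator. For $m\ge2$, Borel's theorem (see [Bu]) has two consequences:

- a primitive element is zero if $\mathrm{sv}$ kills all its $\mathrm{Gal}(k/K)$-conjugates;
- each character of $\mathrm{Gal}(k/K)$ occurs exactly once in the primitive part.

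By Dirichlet's theorem, each non-trivial character occurs exactly once in $\mathcal O_k^\times\otimes\mathbf C$, and the trivial one does not occur.

For a subspace $\Gamma\subset k^\times\otimes\mathbf Q$, let $\mathcal H_\Gamma$ be the largest graded subcoalgebra whose degree one part is $\Gamma\otimes\mathbf C$. It is the Hopf algebra of a Tannakian subcategory $MT_\Gamma$. If $\Gamma$ contains the units, then $MT_\Gamma$ contains the base change of every motive $X$ as in Theorem 2.3.

Now let $f\in\mathcal F(Y_{a,b})$. Choose an $\mathcal O$-lattice $L\subset V$ such that $f$ is a function on the torsion group $(V\otimes\mathbf A)/\hat L$ of the abelian variety $A=V_{\mathbf C}/L=E\otimes_{\mathcal O}L$. For a subspace $W'\subset W$, let $A(W')$ be the abelian subvariety corresponding to $W'^\perp\subset V$.

Choose a lattice $\tilde C\supset L_{\mathfrak p}$ in $V\otimes K_{\mathfrak p}$. Let $C$ and $C(W')$ be the images in $A$ of $\tilde C$ and $\tilde C\cap (W'^\perp\otimes K_{\mathfrak p})$. Define an idempotent
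$$\epsilon=\prod_{W'=a_I+b_J\ne W}\bigl(1-\text{average over }C(W')\bigr)\in\mathbf Q[C].$$
By (G2) we may take $\tilde C$ so large that $\epsilon f=f$.

Let $D_a$ be a $C$-stable finite union of torsion cosets of the $A(a_i)$, including all those which meet the support of $f$. Let $D_b$ be such a union for the $A(b_j)$, including those through $0$. We call $D_a,D_b$ *admissible* if the following holds: whenever $a_I\cap b_J\ne0$, no components of directions $a_i$ $(i\in I)$ and $b_j$ $(j\in J)$ have a common point, even after they are translated by $\mathfrak p$-power torsion points. Then $D_a+D_b$ is a reduced divisor with simple normal crossings.

**Lemma 3.1.**

1. *Suppose that the $\mathbf A'$-projection of the support of $f$ lies in a compact open set $\Pi$ which satisfies (G1) and is a product in the coordinates given by the lines $a_i$. Then admissible divisors exist for small $L$.*
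2. *For admissible divisors, $M=\epsilon H^m(A-D_a,D_b-D_a)$ is a mixed Tate motive over $k$, and*
$$\mathrm{gr}^W_{2r}M=\bigoplus_{W=a_I\oplus b_J,\ |I|=r}\epsilon\,\mathrm{Fun}(Z_{I,J})(-r),$$
*where $Z_{I,J}$ is the finite set of intersection points of components of directions $a_i$ $(i\in I)$ and $b_j$ $(j\in J)$.*

*Proof.* (1) Take the smallest possible divisors. After shrinking $I$, we may assume that $a_I\cap b_J$ is a line $Kv$. If the translated components meet, they have a common torsion point. Let $z$ be the $\mathbf A'$-part of a lift of it. Since $v\in a_I$, the value $z(v)$ is close to the compact set $\{x(v)\mid x\in\Pi\}$, which does not contain $0$. Since $v\in b_J$, it is close to $0$. For small $L$ this is impossible.

(2) By the localization triangles, the motive of the pair is built $C$-equivariantly from twists of the motives of the closed strata. A stratum of positive dimension is a disjoint union of cosets of some $A(W')$ with $W'=a_I+b_J\ne W$. Torsion translations act trivially on the rational motive of an abelian variety. Hence $C(W')$ acts trivially on the motive of the stratum, and $\epsilon$ kills it. Only the sets $Z_{I,J}$ remain. Their points are $k$-rational, and they all contribute in degree $m$. ∎

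We define
$$\xi(a,b,f)=[M;f,\mathrm{ev}_0]\in\mathcal H_m,$$
where $f$ is regarded as a vector of $\mathrm{gr}^W_{2m}M$ and $\mathrm{ev}_0$ is evaluation at $0$ on $\mathrm{gr}^W_0M$.

Enlarging $D_a$ or $D_b$ gives a morphism of motives which respects the vector and the covector. So does enlarging $\tilde C$, once the divisors are stable under the larger group. So does pulling back to a smaller $L$ and discarding the superfluous components of $D_b$. Thus $\xi$ is independent of all choices. By cutting supports into pieces as in Lemma 3.1(1), it extends linearly to $\mathcal F(Y_{a,b})$. It is invariant under isomorphisms of $W$. By the Künneth formula it is multiplicative, up to sign, for direct sums of pairs.

For $t\in\mathbf A^\times$ put $(tf)(g)=f(t^{-1}g)$. The main theorem of complex multiplication [Sh, Theorem 5.4] identifies a Galois conjugate of $A$ with $V_{\mathbf C}/tL$, in such a way that conjugation acts on torsion points by $t$. Therefore
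$$\sigma_t\,\xi(a,b,f)=\xi(a,b,tf),\tag{3.1}$$
where $t\mapsto\sigma_t$ is the suitably normalized reciprocity isomorphism $\mathbf A^\times/K^\times\simeq\mathrm{Gal}(k/K)$.

Suppose that $W=W_1\oplus W_2$ with $W_1=a_I$ and $W_2=b_J$. On $W_1$ we have the pair $(a^1,b^1)$ formed by the $a_i$ $(i\in I)$ and the projections of the $b_j$ $(j\notin J)$. On $W_2$ we have the pair $(a^2,b^2)$ formed by the projections of the $a_i$ $(i\notin I)$ and the $b_j$ $(j\in J)$. Conditions (G1) and (G2) give $Y_{a,b}\subset Y_{a^1,b^1}\times Y_{a^2,b^2}$. So we can write $f=\sum f_1\otimes f_2$ with $f_i\in\mathcal F(Y_{a^i,b^i})$, and we put
$$\Delta(a,b,f)=\sum_{I,J}\mathrm{sgn}(I,I^c)\,\mathrm{sgn}(J^c,J)\sum(a^1,b^1,f_1)\otimes(a^2,b^2,f_2).\tag{3.2}$$
This is a version of the coproduct for pairs of simplices in [BGSV]. It is coassociative: both iterations sum over the same partitions of $a$ and $b$ into three parts, with the signs of these partitions.

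**Proposition 3.2.** *The map $\xi$ commutes with $\Delta$.*

*Proof.* We orient the piece $(I,J)$ of $\mathrm{gr}^WM$ by listing the $a_i$ first and then the $b_j$. Its contribution to $\Delta\xi$ is unchanged by the morphisms used above. So we may assume that $A=A_1\times A_2$ and $C=C_1\times C_2$, where the first factors split along the $a_i$ $(i\in I)$ and the second along the $b_j$ $(j\in J)$. We also take $D_b$ minimal. Then $Z_{I,J}=Z_1\times C_2$ with $Z_1\subset A_1$.

Take the iterated residue in the directions $I$, and then forget the components of $D_b$ whose directions are not in $J$. This is a $C$-equivariant morphism to the motive of an admissible pair on $Z_1\times A_2$. It gives
$$\varphi(z_1,z_2):=[M;f,\mathrm{ev}_{(z_1,z_2)}]=\mathrm{sgn}(I,I^c)\,\xi\bigl(a^2,b^2,f(z_1,z_2+\cdot)\bigr).\tag{3.3}$$
The contribution of $(I,J)$ is obtained by applying $v\mapsto[M;v,\mathrm{ev}_0]$ to the $\mathcal H$-valued function $\varphi$.

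Now use the iterated boundary morphism in the directions $J$. Its source is the pair on $A_1\times C_2$ formed by the components of directions $a_i$ $(i\in I)$ and $b_j$ $(j\notin J)$. It gives
$$[M;v,\mathrm{ev}_0]=\mathrm{sgn}(J^c,J)\,\xi(a^1,b^1,v(\cdot,0)).$$
Together with (3.3), this is (3.2). ∎

For $n\in W$ outside the poles, we regard $\omega_a(n)$ as an element of $\Lambda^mV_{\mathbf C}$. We write $\iota_s$ for contraction with a polyvector $s$.

**Proposition 3.3.** *The distribution*
$$\Psi(a,b,f)=\sum_n\hat f(n)\,\bigl\langle\omega_a(n)\wedge\overline{\omega_b(n)},\mathrm{vol}\bigr\rangle\,\mathbf e_n$$
*is continuous near $0$, and $\mathrm{sv}\,\xi(a,b,f)=\pm(2\pi i)^{-m}\Psi(a,b,f)(0)$, with a sign depending only on $m$. In particular $Z(a,b,f)$ exists and lies in $K^\times(2\pi i)^m\,\mathrm{sv}\,\xi(a,b,f)$.*

*Proof.* We may assume that $f$ is real and as in Lemma 3.1(1). The current $\sum\hat f(n)\mathbf e_n\iota_{\omega_a(n)}\mathrm{vol}$ equals $\pm\bar\omega$, where $\omega=\epsilon\omega$ is the logarithmic $m$-form along $D_a$ with iterated residues $f$. For $m=1$ this holds because $\partial$ of the current is $2\pi i\delta_f$. The general case follows by taking products, on a lattice split along $a$. The same construction for $b$ and $\epsilon\delta_0$ gives a logarithmic form $\nu$ along $D_b$, which represents the covector $\mathrm{ev}_0$.

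For logarithmic forms along the two parts of a simple normal crossing divisor, Brown and Dupont [BD] prove that the single-valued period is the absolutely convergent integral $\pm(2\pi i)^{-m}\int_A\nu\wedge\bar\omega$.

If we translate $\omega$ by $z$, the integral becomes a convolution, whose Fourier series is $\pm\Psi(z)$. For small $z$ the crossings remain normal, so the integrands are bounded in $L^{3/2}$. Hence the integral is continuous in $z$ near $0$. ∎

From now on, $\Gamma\subset k^\times\otimes\mathbf Q$ denotes the space of values of $\xi$ for $m=1$ and $\mathbf Q$-valued $f$. By Proposition 3.2, all values of $\xi$ lie in $\mathcal H_\Gamma$. We shall deduce the main theorem from the following statement.

**Theorem 3.4.** *The values of $\xi$ span $\mathcal H_\Gamma$ in positive degrees, and $\Gamma\supset\mathcal O_k^\times\otimes\mathbf Q$.*

## 4. Preparation on restricted Steinberg modules

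Let $\mathrm{St}(W)$ be the complex span of the forms $\omega_a$. For $W=W_1\oplus W_2$, the wedge product gives a map $\mathrm{St}(W_1)\otimes\mathrm{St}(W_2)\to\mathrm{St}(W)$. We write $[p]$ for the generator of $\mathrm{St}(Kp)$.

The spaces $\mathrm{St}(W/W')$ are linearly independent spaces of forms on $W$ [OS]. Contraction $\iota$ with the Euler vector field satisfies
$$\iota(d\log h\wedge s)+d\log h\wedge\iota s=s\qquad(0\ne h\in V).\tag{4.1}$$
Put $H=\ker h$. Applying (4.1) in top degree, we obtain
$$\mathrm{St}(W)=\bigoplus_{h(p)=1}\mathrm{St}(H)[p],\qquad [p_1]\cdots[p_m]=\sum_j\pm\Bigl(\prod_{i\ne j}[p_i-p_j]\Bigr)[p_j]\tag{4.2}$$
when all $h(p_i)=1$. Also, for any line $l$, partial fractions give
$$\omega_a=\sum_i\omega_{(a_1,\dots,a_{i-1},l,a_{i+1},\dots,a_m)},\tag{4.3}$$
where degenerate terms are omitted.

**Definition 4.1.**

1. Put $S(W)=\sum_a\omega_a\otimes\mathcal F(Y_a)\subset\mathrm{St}(W)\otimes\mathcal F(W)$.
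2. The bar complex $B(W)$ has terms $B_r=\bigoplus S(W_1)\otimes\dots\otimes S(W_r)$, summed over ordered decompositions of $W$ into non-zero subspaces. Its differential multiplies adjacent factors.
3. Put $R(W)=\ker(B_m\to B_{m-1})$. Deconcatenation makes $R$ a coalgebra.
4. Put $P(W)=\bigoplus_{a,b}\mathcal F(Y_{a,b})$. Iterating (3.2) until all factors have dimension one gives the *symbol* $\mathrm{sym}:P(W)\to B_m(W)$.

For $m=2$ the symbol is
$$([a_1|b_2]-[a_1|b_1]+[a_2|b_1]-[a_2|b_2])\otimes f,$$
with degenerate terms omitted. It is a cycle by (4.3). By coassociativity, $\mathrm{sym}$ is therefore a coalgebra map $P\to R$ in all dimensions. By (3.2), the symbol of a direct sum of pairs is the shuffle product of their symbols.

All these spaces are spaces of compactly supported sections of sheaves on the totally disconnected space $Y(W)$. So exactness and surjectivity can be checked on stalks.

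Without genericity conditions, the first part of the next proposition is due to Miller, Nagpal and Patzt [MNP], and the second to [CRR]. We adapt the use of an auxiliary linear form in [CRR].

**Proposition 4.2.** *The homology of $B(W)$ is concentrated in degree $m$. The space $R(W)$ is spanned by symbols of direct sums of Coxeter pairs.*

*Proof.* We work at a point $(n,x)$ and use induction on $m$. A decomposition of $W$ gives each summand its own point. The stalk of $S$ is spanned by the frames on whose lines both $x$ and the components of $n$ are non-zero.

*Step 1.* Fix $h$. Consider tensors in which each factor has one of the following forms.

- It lies in $S(W_i)$, with $W_i\subset H$.
- It is a *marked* factor $s[p]$, with $h(p)=1$, $W_i=(W_i\cap H)\oplus Kp$ and $s\in S(W_i\cap H)$. Here $S(0)=\mathbf C$.

The *mass* of a marked factor is the coefficient of $p$ in $n$. Let $B^h$ be the span of those tensors for which the values $x(p)$ are distinct and non-zero, and no non-empty set of masses has sum zero.

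The space $B^h$ is a subcomplex. Indeed, by (4.2), the product $[p][p']$ is a combination of $[p'-p][p]$ and $[p'-p][p']$. In these terms $x(p'-p)\neq0$, the coefficient of $p'-p$ is one of the two masses up to sign, and the new mass is their sum.

Every given chain lies in $B^h$ for some $h$. Indeed, by (4.2) it suffices that, for each of the finitely many frames involved, no line lies in $H$ and the generators normalized by $h$ satisfy the above conditions. This excludes finitely many proper subspaces of $V$.

*Step 2.* Filter $B^h$ by the number $d\geq1$ of marked factors. By (4.2), each graded piece is a direct sum of complexes indexed by the sequence $(p_1,\dots,p_d)$ and a complement $H'\subset H$ of its span. Each of these complexes is the value on $H'$ of an iterated two-sided bar construction, in which every marked factor is a copy of the bimodule $S$.

The part beginning with the first marked factor is a resolution of the trivial module. So we obtain a quasi-isomorphism to $B(H')$, shifted by $d$, by taking the coefficient of the tensors ending in $[p_1|\cdots|p_d]$. By induction, the homology lies in degree $d+\dim H'=m$. This proves the first assertion.

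*Step 3.* We check that the Coxeter pair of $(p_1,\dots,p_d)$ is generic. Regard its lines as edges of a graph with vertices $0,p_1,\dots,p_d$. A non-zero $a_I\cap b_J$ gives a cycle in this graph, and so contains some $p_i$ or $p_i-p_j$. A proper $a_I+b_J$ leaves a connected component not containing $0$, and the sum of the coordinates over this component vanishes on $a_I+b_J$. Thus (G1) and (G2) follow from the conditions defining $B^h$.

In the symbol of this pair, the last letter is $p_1$ or some $p_j-p_{j-1}$. In the first case $p_1$ is deleted. In the second case one of $p_j,p_{j-1}$ is deleted and its mass passes to the other. What remains is again a Coxeter pair. Hence the symbol lies in $B^h$, and its only word with $d$ marked letters is $\pm[p_d|\cdots|p_1]$.

Add to this pair direct sums of generic Coxeter pairs on $H'$. The symbols are shuffle products, and they lie in $B^h$. By Step 2 and induction, their leading terms span the cycles of degree $m$ in each graded piece. Descending induction on $d$ finishes the proof. ∎

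Let $\Omega^r(W)=\bigoplus R(W_1)\otimes\dots\otimes R(W_r)$ be the cobar complex of $R$. Since $R\to B$ is a quasi-isomorphism of coalgebras, bar–cobar duality gives an exact sequence
$$0\to R(W)=\Omega^1\to\Omega^2\to\dots\to\Omega^m\to S(W)\to0.\tag{4.4}$$

For $0\ne W'\subsetneq W$, let $T(W')\subset\mathrm{St}(W/W')\otimes\mathcal F(W)$ be spanned by the elements $d\log\lambda_1\wedge\dots\wedge d\log\lambda_j\otimes f$. Here $(\lambda_i)$ is a basis of $W'^\perp$, and $f$ is supported where $x|_{W'}\ne0$ and all $\lambda_i(n)\ne0$. Put $T_r=\bigoplus_{\dim W'=r}T(W')$. Resolutions similar to the following one appear in the work of Xu [X].

**Proposition 4.3.** *Contraction $\iota$ gives an exact sequence*
$$0\to S(W)\to T_1\to\dots\to T_{m-1}\to\mathcal F(Y^\circ)\to0.\tag{4.5}$$

*Proof.* All stalks vanish outside $Y^\circ$. The first map is injective by (4.1). At a point of $Y^\circ$, let $s$ be a cycle in one of the other terms. Then $s=\iota(d\log h\wedge s)$, and we must check that $d\log h\wedge s$ lies in the preceding term for general $h$.

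For general $h$ we have $h(n)\ne0$. Moreover, if $x|_{W'}\neq0$ and $\dim W'\ge2$, then $x$ is non-zero on $W'\cap\ker h$. This settles all terms except $T_1$. If $W'$ is a line, the frame with coordinates $h,\lambda_1,\dots,\lambda_{m-1}$ consists of $W'$ and the intersections of $\ker h$ with certain planes containing $W'$. The same remark shows that $x$ is non-zero on all these lines. ∎

## 5. The second reduction, from motives to symbols

Let $\mathcal D^{p,q}$ be the space of $(p,q)$-currents on $V_{\mathbf C}$ which are periodic under some lattice of $V$, have no constant Fourier term, and are smooth near $0$. The Green operator preserves these conditions. Hence the sequences
$$0\to\mathcal D^{0,0}\xrightarrow{\bar\partial}\cdots\xrightarrow{\bar\partial}\mathcal D^{0,m}\to0,\qquad
0\to\mathcal D^{0,m}\xrightarrow{\partial}\cdots\xrightarrow{\partial}\mathcal D^{m,m}\to0\tag{5.1}$$
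are exact sequences of $GL(W)$-modules.

**Proposition 5.1.** *There are equivariant morphisms from (4.4) and (4.5) to the two sequences (5.1), agreeing on $S(W)$. On $\mathcal F(Y^\circ)$ the map is $f\mapsto\delta_f$. The map $\Phi:R(W)\to\mathcal D^{0,0}$ satisfies*
$$\mathrm{sv}\,\xi(\alpha)=c_m\,\Phi(\mathrm{sym}\,\alpha)(0)\qquad(\alpha\in P(W)),$$
*with a constant $c_m\ne0$.*

*Proof.* We ignore non-zero constants depending only on degrees, since they can be absorbed by rescaling the maps. On the terms of (4.5), put
$$J(s\otimes f)=\sum_n\hat f(n)\,\mathbf e_n\,\iota_{s(n)}\mathrm{vol}.$$
On the mode $\mathbf e_n$, the operator $\partial$ is $2\pi i\,n\wedge$. So $J$ carries $\iota$ to $\partial$.

For an element of $T(W')$, the current is supported on the translates of $W'^\perp\otimes\mathbf C$ through the support of $\delta_f$, and these miss $0$. For an element of $S(W)$, it is a sum of exterior products of one-dimensional currents which are smooth near $0$. Thus $J$ takes values in $\mathcal D$.

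Put $\Phi=1$ in dimension zero. For $\rho\in R(W)$, let $\sum\rho'\otimes\rho''$ be the component of $\Delta\rho$ of type $(m-1,1)$, and define $\Phi(\rho)\in\mathcal D^{0,0}$ by
$$\bar\partial\,\Phi(\rho)=\sum\Phi(\rho')\boxtimes J(\rho'').\tag{5.2}$$
The right side is closed, because the last two letters of $\rho$ multiply to zero in $S$. So there is a unique solution.

On $\Omega^r$, send $\rho_1\otimes\dots\otimes\rho_r$ to $\Phi(\rho_1)\boxtimes J(\rho_2)\boxtimes\dots\boxtimes J(\rho_r)$ if $\rho_2,\dots,\rho_r$ have dimension one, and to $0$ otherwise. Splitting $\rho_1$ corresponds to $\bar\partial$ by (5.2). Splitting a later factor of dimension two contributes zero. So this is a morphism of complexes.

Finally we compute $\bar\partial\Psi(a,b,f)$. The operator $\bar\partial$ replaces $\omega_b$ by $\iota\omega_b=\sum_j(-1)^{j-1}\omega_{b\bmod b_j}$. In the $j$-th term, expand $\omega_a$ by (4.3) with $l=b_j$. The term $(i,j)$ is then $\sum\Psi(a^1,b^1,f_1)\boxtimes J([b_j]\otimes f_2)$, where $I=\{i\}^c$ and $J=\{j\}$. Its sign is $(-1)^{i+j}$, as in (3.2). So $\Psi$ satisfies the recursion (5.2), and by induction it is a constant multiple of $\Phi\circ\mathrm{sym}$. Now apply Proposition 3.3. ∎

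**Corollary 5.2.** *The map $\xi$ factors through a $GL(W)$-invariant coalgebra map $\xi:R(W)\to\mathcal H_\Gamma$.*

*Proof.* The symbol is surjective by Proposition 4.2, and bijective for $m=1$. Let $m\ge2$ and $\mathrm{sym}\,\alpha=0$. By induction and Proposition 3.2, $\xi(\alpha)$ is primitive. For every idele $t$ we have $\mathrm{sym}(t\alpha)=0$. So $\mathrm{sv}$ kills all conjugates of $\xi(\alpha)$, by (3.1) and Proposition 5.1. Borel's theorem gives $\xi(\alpha)=0$. ∎

## 6. The third reduction, from symbols to the homology of $GL_m$

Put $G=GL(W)$, regarded as an algebraic group over $K$.

**Proposition 6.1.** *We have $H_*(G(K),T_r)=0$ for $0<r<m$. Hence*
$$H_j(G(K),S(W))\simeq H_{j+m-1}(G(K),\mathcal F(Y^\circ)).$$

*Proof.* Let $N=\mathrm{Hom}(W/W',W')$. Let $K^\times\times K^\times$ act by scalars on $W'$ and on a complement. The group $N\rtimes(K^\times)^2$ is normal in the stabilizer of $W'$. By Shapiro's lemma it suffices to show that its homology with coefficients in $T=T(W')$ vanishes.

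The action of $N$ extends to a smooth action of $N\otimes\mathbf A$. Writing $N$ as a union of lattices, we get
$$H_q(N,T)=\Lambda^q_{\mathbf Q}N\otimes T_{N\otimes\mathbf A}.$$
We show that $(K^\times)^2$ has no homology on these spaces. Write $T=T_{\mathfrak p}\otimes T'$ according to $\mathbf A=K_{\mathfrak p}\times\mathbf A'$.

(I) *The case $q>0$.* Let $\pi$ generate a positive power of $\mathfrak p$, and put $\tau=(\pi,1)$. The elements of $T_{\mathfrak p}$ are supported where $n\notin W'\otimes K_{\mathfrak p}$. So their coinvariants are obtained by integrating in $n$ along $W'\otimes K_{\mathfrak p}$. Since a Fourier transform behaves as a density, $\tau$ acts trivially on these coinvariants.

At all other primes $\pi$ is a unit, so each vector of $T'$ is fixed by a power of $\tau$. On $\Lambda^q_{\mathbf Q}N$ the eigenvalues of $\tau$ have absolute value $|\pi|^q\ne1$. Thus $\tau-1$ is bijective on $H_q(N,T)$.

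(II) *The case $q=0$.* Enumerate the primes other than $\mathfrak p$, and filter $T'$ by the first prime $\mathfrak q$ at which $x|_{W'}\neq0$. This filtration is exhaustive because supports are compact. The corresponding graded piece has the tensor factor $C_c^\infty(\{x_{\mathfrak q}|_{W'}\ne0\})$, whose coinvariants are obtained by integrating along $W'^\perp\otimes K_{\mathfrak q}$.

Let $\pi'$ generate a positive power of $\mathfrak q$, and put $\tau=(1,\pi')$. Then $\tau$ acts on the coinvariants of this factor by $|\pi'|_{\mathfrak q}^{\pm(m-r)}\ne1$. Each vector of the other factors is fixed by a power of $\tau$. So $\tau-1$ is bijective on the coinvariants of the graded piece. Since taking coinvariants under $N\otimes\mathbf A$ is exact, the proposition follows. ∎

We need the following results on automorphic forms. Let $\mathcal A$ be the space of automorphic forms on $G$ which are invariant under $\mathbf R_{>0}$ and have the generalized infinitesimal character of the trivial representation. Let $H^q(-)$ denote relative Lie algebra cohomology for $GL_m(\mathbf C)/\mathbf R_{>0}$ and $U(m)$.

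**Fact 6.2.**

1. The direct limit of the cohomology of the adelic locally symmetric spaces of $G$ is $H^q(\mathcal A)$ [F, Theorem 18]. Equivalently, $H^q(\mathcal A)$ is the contragredient of the admissible $G(\mathbf A)$-module $\mathbf H_q=H_q(G(K),C_c^\infty(G(\mathbf A)))$.
2. The space $\mathcal A$ is the direct sum of subspaces $\mathcal A_\phi$ indexed by cuspidal supports $\phi$ [FS].
3. Each $\mathcal A_\phi$ has a finite filtration whose quotients are sums of direct summands of modules $\mathrm{Ind}_Q^G(\sigma\otimes\mathrm{Sym}\,\mathfrak a_Q)$. Here $Q$ is a parabolic subgroup, and $\mathfrak a_Q$ is the split centre of its Levi subgroup modulo that of $G$. The representation $\sigma$ has support $\phi$, and is the twist of a discrete automorphic representation of the Levi subgroup by an exponent in the closed positive chamber [F, Theorem 14].

**Proposition 6.3.** *For $m\ge2$ and $i\le 2m-3$, we have $H_i(G(K),\mathcal F(Y^\circ))=0$.*

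*Proof.* The space $\mathcal F^\circ=\mathcal F(Y^\circ)$ is a smooth $G(\mathbf A)$-submodule of $\mathcal F(W)$. A projective resolution of it gives a spectral sequence
$$H_p(G(\mathbf A),\mathbf H_q\otimes\mathcal F^\circ)\Rightarrow H_{p+q}(G(K),\mathcal F^\circ),$$
where the left side is smooth homology. Fix $q\le2m-3$ and a cuspidal support $\phi$. We show that the corresponding summand of the left side vanishes. Put $\nu_i=|\cdot|^{(m+1)/2-i}$.

*Step 1.* For a finite prime $v$, the module $C_c^\infty(K_v^m)$ is an extension of the trivial module by $C_c^\infty(K_v^m-0)$. By the Mellin transform, the latter embeds in a product of spaces of homogeneous functions. The supercuspidal supports of these spaces, and of the trivial module, have the form $\Theta\cup\{\chi_v\}$. Here $\chi_v$ is a character, and $\Theta$ is $\{\nu_1,\dots,\nu_m\}$ with one end removed, the same end for all $v$. Such supports form a closed subset of the Bernstein variety.

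Suppose that the local support of $\phi$ lies outside this subset for some $v$. Then an element of the Bernstein centre [Be] kills $\mathcal F^\circ$ and is invertible on $H^q(\mathcal A_\phi)$. So the summand vanishes.

*Step 2.* Otherwise, comparison of central characters shows that the $\chi_v$ are the components of a Hecke character $\chi$. A cuspidal support is determined by its local components [JS], so $\phi=\Theta\cup\{\chi\}$. The infinitesimal character forces $\chi$ to be the missing $\nu_i$ times a character of finite order.

By [MW], a discrete representation with such a support is a character on each block of the Levi subgroup, and the exponents in each block are consecutive. Positivity puts the blocks in decreasing order. So, with unnormalized induction, the modules in Fact 6.2(3) are
$$\mathrm{Ind}_Q^G(\psi\,\delta_Q\otimes\mathrm{Sym}\,\mathfrak a_Q),$$
where $\psi$ has finite order and $\delta_Q$ is the modulus character.

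Let $\mathfrak n$ be the nilradical of $Q$ at the archimedean place. The cohomology of the induced module is computed from the cohomology of the Levi subgroup with coefficients in $H^j(\mathfrak n)\otimes\delta_Q\otimes\mathrm{Sym}\,\mathfrak a_Q$. The generalized weight zero of $\mathfrak a_Q$ occurs only for $j=\dim_{\mathbf R}\mathfrak n$. If $Q\ne G$, this number is at least $2m-2$. So only $Q=G$ contributes in degree $q$, and $G(\mathbf A)$ acts on $H^q(\mathcal A_\phi)$ through a character $\psi$ of finite order.

*Step 3.* Filter $\mathcal F^\circ$ as in case (II) above. Each graded piece has a tensor factor $C_c^\infty(K_{\mathfrak q}^m-0)$. This is compactly induced from $GL_{m-1}(K_{\mathfrak q})\ltimes K_{\mathfrak q}^{m-1}$. By Shapiro's lemma, its homology after twisting by $\psi^{-1}$ is the homology of $GL_{m-1}(K_{\mathfrak q})$ with coefficients in $\psi^{-1}|\det|^{\pm1}$. The centre acts non-trivially on this character, so the homology vanishes. ∎

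## 7. Primitive elements and values of $L$-functions

Put
$$\mathcal N=\bigoplus_{m\ge1}C_\bullet\bigl(GL_m(K),\Omega^\bullet(K^m)\bigr),$$
where the group chains $C_j(-,\Omega^r)$ have degree $r-j$. Block sum, the shuffle product of chains, and concatenation make $\mathcal N$ an associative differential graded algebra. By Corollary 5.2, there is a morphism $\Xi$ of differential graded algebras from $\mathcal N$ to the cobar algebra of $\mathcal H_\Gamma$. It is $\xi^{\otimes r}$ on $C_0$ and zero on $C_j$ for $j>0$.

By (4.4) and Proposition 6.1, the $m$-th summand of $H^i(\mathcal N)$ is $H_{2m-1-i}(GL_m(K),\mathcal F(Y^\circ))$. So Proposition 6.3 gives
$$H^2(\mathcal N)=0.\tag{7.1}$$
The map $\Xi$ sends $H^1(\mathcal N)$ to primitive elements. Up to sign, it is the composite of $\xi$ with the connecting homomorphism
$$H_{2m-2}(G(K),\mathcal F(Y^\circ))\to H_0(G(K),R(W))$$
of (4.5) and (4.4). Ideles act on both sequences, compatibly with (3.1).

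**Proposition 7.1.** *Let $m\ge1$ and let $f_1\in\mathcal F(Y^\circ)$ be a function for a one-dimensional space. There is an element $\eta\in\Xi(H^1(\mathcal N))$ of degree $m$ and a constant $c\ne0$ such that*
$$\mathrm{sv}(\sigma_t\eta)=c\sum_{n\in K^\times}\hat f_1(tn)\,|tn|_{\mathbf A}^m\qquad(t\in\mathbf A^\times).\tag{7.2}$$

*Proof.* For $m=1$ this is Proposition 3.3, with the summation of Definition 2.2, since $|n|_{\mathbf A}=|n|^{-2}$.

Let $m\ge2$, and write the points of $V=K\oplus K^{m-1}$ as $(z_1,z')$. Put $f=f_1\otimes\mathbf 1_{\hat{\mathcal O}^{m-1}}\in\mathcal F(Y^\circ)$. A vector $\lambda\in K^{m-1}$ acts by the shear $(z_1,z')\mapsto(z_1,z'+z_1\lambda)$. Choose a lattice $N_0\subset K^{m-1}$ such that $z_1N_0\subset\hat{\mathcal O}^{m-1}$ for all $z_1$ in the support of $f_1$. Then $N_0\simeq\mathbf Z^{2m-2}$ fixes $f$.

Let $\eta$ be the image of the cycle $[N_0]\otimes f$. By Proposition 5.1, up to a non-zero constant, $\mathrm{sv}(\eta)$ is obtained by applying the connecting homomorphisms of (5.1) to $[N_0]\otimes\delta_f$ and evaluating at $0$.

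Write $\sum_{g\in\mathcal O^{m-1}}\delta_g=\mu+\partial\gamma$, where $\mu$ is a constant form and $\gamma$ is $\mathcal O^{m-1}$-periodic. The current $\delta_{f_1}\boxtimes\gamma$ vanishes near $0$. It is $N_0$-invariant, because it has top degree in $z_1$ and $N_0$ acts on each fibre of its support by periods of $\gamma$. So the term $\partial(\delta_{f_1}\boxtimes\gamma)$ is killed by the first connecting homomorphism, and we may replace $\delta_f$ by $\delta_{f_1}\boxtimes\mu$.

Now restrict (5.1) to the currents whose coefficients depend only on $z_1$. On these, the differentials are $\partial_{\bar z_1}\otimes(d\bar z_1\wedge)$ and $\partial_{z_1}\otimes(dz_1\wedge)$. Both derivatives are invertible on the coefficients. The group $N_0$ acts only on the constant forms, through $dz_j\mapsto dz_j\pm\lambda_jdz_1$.

Put $\bar W=W_{\mathbf C}/\mathbf C\,dz_1$. The complex $(\Lambda^\bullet W_{\mathbf C},dz_1\wedge)$ is obtained by splicing the extensions
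$$0\to\Lambda^{j-1}\bar W\to\Lambda^jW_{\mathbf C}\to\Lambda^j\bar W\to0\qquad(1\le j\le m-1).$$
The cocycle of each is contraction with $\lambda$, up to sign. So the Yoneda class of the complex is $\pm(m-1)!\,\lambda_2\cup\dots\cup\lambda_m$. The antiholomorphic complex gives the conjugate class. The value of their product on $[N_0]$ is a non-zero multiple of the covolume of $N_0$.

Therefore $\mathrm{sv}(\eta)$ is a non-zero constant times the value at $0$ of $(\partial_{z_1}\partial_{\bar z_1})^{-m}\delta_{f_1}$. That is,
$$\mathrm{sv}(\eta)=c\sum_{n\neq0}\hat f_1(n)\,|n|^{-2m}.$$
For $\sigma_t\eta$ we repeat the computation with $tf$ and the same $N_0$. The form $\mu$ is multiplied by $|t|_{\mathbf A}^{m-1}$, and $\hat f_1(n)$ is replaced by $|t|_{\mathbf A}\hat f_1(tn)$. This gives (7.2). ∎

**Corollary 7.2.** *The space $\Xi(H^1(\mathcal N))$ is the whole primitive part of $\mathcal H_\Gamma$, and $\Gamma$ contains $\mathcal O_k^\times\otimes\mathbf Q$.*

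*Proof.* In degree one, the first assertion is the definition of $\Gamma$. The image of $\Xi$ is Galois stable. Let $\chi$ be a character of $\mathbf A^\times/K^\times$. Integrating (7.2) against $\chi$, we get a non-zero multiple of Tate's integral
$$\int_{\mathbf A^\times}\hat f_1(t)\chi(t)|t|_{\mathbf A}^m\,d^\times t.$$
For $m=1$ it is understood by analytic continuation. This is legitimate because $\hat f_1$ has mean zero, so that (7.2) converges when ordered by $|n|$. For $f_1=\bigotimes f_v$, the integral is $L(\chi,m)$ times finitely many normalized local integrals.

The function $f_1$ lies in $\mathcal F(Y^\circ)$ if $\hat f_{\mathfrak p}(0)=0$ and $f_{\mathfrak q}(0)=0$ for some $\mathfrak q\ne\mathfrak p$. The local integral is a non-zero functional on $C_c^\infty(K_v^\times)$, so the first condition does not force it to vanish. The second condition says $\int\hat f_{\mathfrak q}\,dx=0$. It forces vanishing only if the two functionals are proportional, which requires $\chi_{\mathfrak q}|\cdot|^m=|\cdot|$.

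For $m\ge2$ this never happens, and $L(\chi,m)\ne0$. So every character occurs in the image, and Borel's theorem gives the first assertion.

For $m=1$ and $\chi\ne1$, we again have $L(\chi,1)\neq0$. Impose $f_{\mathfrak q}(0)=0$ at two primes $\mathfrak q\ne\mathfrak p$ with $\chi_{\mathfrak q}\ne1$. We can still make Tate's integral non-zero.

The element $\eta=\xi(f_1)$ is a linear combination of ratios $u(c)/u(c')$. Here $c,c'\in C$, and the divisor of $u$ is supported on torsion points whose orders are divisible by both chosen primes. The curve has potentially good reduction, and a torsion point whose order is not a prime power does not reduce to $0$. So the divisor of $u$ stays disjoint from $C$ modulo every prime, and the ratios are units. Dirichlet's theorem gives the second assertion. ∎

## 8. Proof of the main theorem

*Proof of Theorem 3.4.* Let $\mathcal V$ be the primitive part of $\mathcal H_\Gamma$, and choose a homogeneous basis of it. By Corollary 7.2, each basis vector $v$ equals $\Xi(c_v)$ for a cocycle $c_v\in\mathcal N^1$. For a longer word $w$ in this basis, we construct $c_w\in\mathcal N^1$ by induction on the length, so that
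$$dc_w=\sum_{w=w'w''}c_{w'}c_{w''},$$
where $w'$ and $w''$ are non-empty. This is possible by (7.1), because the right side is closed.

The map $w\mapsto\Xi(c_w)$ is a coalgebra map from the tensor coalgebra $T^c(\mathcal V)$ to $\mathcal H_\Gamma$. In positive degrees, its image lies in the span of the values of $\xi$.

A graded projection $\mathcal H_\Gamma\to\mathcal V$ induces a coalgebra map $\mathcal H_\Gamma\to T^c(\mathcal V)$. This map is injective, because it is injective on primitive elements. The composite endomorphism of $T^c(\mathcal V)$ is the identity modulo shorter words, so it is bijective. Hence $T^c(\mathcal V)\to\mathcal H_\Gamma$ is surjective. The statement on units is in Corollary 7.2. ∎

*Proof of Theorem 2.3.* By Theorem 3.4, $X$ belongs to $MT_\Gamma$, and all its matrix coefficients are linear combinations of matrix coefficients of the motives $M$. This gives (1). Applying $\mathrm{sv}$ and Proposition 3.3 gives the first two assertions of (3).

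By Proposition 4.2, Corollary 5.2 and multiplicativity, the algebra $\mathcal H_\Gamma$ is generated by the values of $\xi$ on Coxeter pairs. We may take the functions $f$ to be $\mathbf Q$-valued, and then the same holds over $\mathbf Q$. This gives the last assertion of (3).

It remains to prove (2). Let $\mathcal P$ be the graded ring of effective motivic periods of $MT_\Gamma$, and let $\mathbf L\in\mathcal P$ be the motivic $2\pi i$. The quotient $\mathcal P/\mathbf L\mathcal P$ is the rational form of $\mathcal H_\Gamma$. The projection replaces a Betti cycle by its restriction to the weight zero part [Br2]. By induction on the weight, it suffices to lift each Coxeter value $\xi(a,b,f)$ to a homogeneous element of $\mathcal P$ whose period is a rational combination of elliptic iterated integrals.

We may take $f$ as in Lemma 3.1(1), $A=E^m$ and $C=C_0^m$. The components of $D_a$ have the form $z_i=g$, with $g$ in a finite set $\Sigma\subset E$ of torsion points which are not of $\mathfrak p$-power order. The divisor $D_b$ is given by $z_1\in C_0$ and $z_i-z_{i-1}\in C_0$.

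Choose a torsion point $y$ which differs from $0$ and from all points of $\Sigma$ modulo $\mathfrak p$-power torsion. Add the components $z_m\in y+C_0$ to $D_b$. The crossings remain normal, even after translations by $\mathfrak p$-power torsion points. As in Lemma 3.1, we obtain a mixed Tate motive $M^+$. The residue computation (3.3) shows that every coefficient $[M^+;f,\mathrm{ev}_z]$ is a value of $\xi$ or a constant. So the submotive generated by $f$ lies in $MT_\Gamma$.

For $c\in C_0$, choose a path $\gamma_c$ in $E-\Sigma$ from $0$ to $y+c$. The simplex
$$\{(\gamma_c(t_1),\dots,\gamma_c(t_m))\mid 0\le t_1\le\dots\le t_m\le1\}$$
is a relative cycle. Its restriction to weight zero is a signed sum of the evaluations at its vertices $(0,\dots,0,y+c,\dots,y+c)$.

Average these cycles over $c\in C_0$. For each vertex other than the origin, this is an average over one of the groups $C(W')$, so it is killed by $\epsilon$. Hence the motivic period of the form $\omega$ of Proposition 3.3 over the averaged cycle lifts $\pm\xi(a,b,f)$.

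Finally, $\omega$ is a rational combination of exterior products of forms of the third kind on $E$, each with rational residues at points of $\Sigma$ and zero average over $C_0$. Let $u$ be a function whose divisor is a multiple of such a residue divisor. The norm of $u$ under $C_0$ is constant, so $d\log u$ also has zero average. Hence the form is a rational multiple of $d\log u$. The period is therefore a rational combination of the integrals $\int_{\gamma_c}d\log u_1\cdots d\log u_m$. ∎
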